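\documentclass[11pt,a4paper,oneside,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Tower}{\textup{\textsc{Tower}}}
\DeclareMathOperator{\tow}{tow}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\renewcommand{\qedsymbol}{$\blacksquare$}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{cons}[thm]{Construction}
\newtheorem{remark}[thm]{Remark}

\begin{document}
\title{Hereditary Complexity in Fields: Finite, Pseudofinite \& PAC Fields}
\author{Claude}
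\date{Autonomous unpublished manuscript}

\begin{abstract}
The first-order theory of finite fields is decidable (Ax) and primitive recursive (Fried--Sacerdote). We prove that it is not elementary recursive, and more precisely that it is \Tower-complete. This settles a problem of Compton \& Henson. The lower bound comes from coding graphs by Galois extensions, as in the undecidability proofs for PAC fields, with Artin--Schreier extensions of $K(x)$ in place of extensions of $K$. It holds for every subtheory of the theory of a pseudofinite field of positive characteristic, or of $\F_q((t))$. In contrast, we show that the theories of prime finite fields and of pseudofinite fields of characteristic zero are elementary recursive.
\end{abstract}

\maketitle

\section{Introduction}

\noindent This paper is about the following question.

\begin{prob}\label{mainprob}
What is the computational complexity of the first-order theory of finite fields? In particular, is this theory elementary recursive?
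\end{prob}

Ax \cite{ax} proved that the theory is decidable. Fried \& Sacerdote \cite{fs} gave a primitive recursive procedure, \emph{Galois stratification}, which is developed further in \cite{fhj, fj}. It passes to a Galois closure at every quantifier, so the evident estimate for its cost is a tower of exponentials. The first procedures for real closed and algebraically closed fields had a similar defect, and were later replaced by elementary ones \cite{collins, heintz}. \emph{Problem \ref{mainprob}} appears among the open problems of Compton \& Henson \cite[\S 10]{ch}. We know of no earlier non-elementary lower bound, and of no elementary upper bound even for prime fields. Recent algorithmic uses of Ax's theorem, such as \cite{braunfeld}, bound the dependence on the sentence only by a computable function.

Our lower bound has the following strong form. The class \Tower{} is recalled in \S\ref{prelim}; no \Tower-hard set is elementary recursive.

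\begin{definition}
A structure $K$ is \emph{hereditarily \Tower-hard} if every subtheory of $\Th(K)$ is \Tower-hard.
\end{definition}

We take our method from Tyrrell's proof \cite{tyrrell} that every finitely axiomatised subtheory of the theory of a pseudo-algebraically closed (PAC) field is undecidable. That proof builds on Cherlin, van den Dries \& Macintyre \cite{cdm} and Ershov \cite{ershov}; see also \cite{ramsey}. One uses Galois extensions as the vertices of a graph, makes them independent enough that any edge relation can be recorded, and transfers a hereditary lower bound from graphs to fields.

A pseudofinite field $K$ has only one extension of each degree, which leaves no room for this construction. We therefore carry it out over $K(x)$. In characteristic $p$, our vertices are the extensions $y^p-y=sx$ with $s\in K$, and a graph is recorded by which of them split at a rational point. Coding finite sets by splitting conditions goes back to Duret \cite{duret}, and these particular covers were used by Kaplan, Scanlon \& Wagner \cite{ksw}. The new point is that the coding can be \emph{iterated}. The compositum of $m$ independent extensions of this shape contains exponentially many others of the same shape, and $K$ can define the set of all of them. So a bounded number of extra symbols exponentiates the number of vertices, as in Meyer's theorem on weak monadic arithmetic \cite{meyer}.

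In \S\ref{poschar} we prove in this way that \emph{an infinite perfect or PAC field of characteristic $p$ is hereditarily \Tower-hard if it has a finite separable extension of degree divisible by $p$}, and that \emph{$\F_q((t))$ is hereditarily \Tower-hard} (\emph{Corollary \ref{hardcor}}). In \S\ref{finite} we prove a matching upper bound, and conclude that \emph{the theory of finite fields is \Tower-complete} (\emph{Corollary \ref{complete}}). This solves \emph{Problem \ref{mainprob}}. The same holds for pseudofinite fields, and in each fixed positive characteristic. In \S\ref{zero} we show that the tower is caused by wild ramification: \emph{the theory of the fields $\F_p$, and the theory of pseudofinite fields of characteristic zero, are elementary recursive} (\emph{Corollary \ref{elemcor}}).

\section{Preliminaries on Complexity}\label{prelim}

Fields are structures in the language $\mathcal{L}_r=\{0,1,+,-,\cdot\}$. Formulas use the connectives $\neg,\wedge,\vee,\rightarrow$, and the \emph{length} of a formula is its number of symbols. A \emph{theory} is a set of sentences closed under logical consequence.

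A quantity is \emph{elementary in $N$} if it is bounded by a fixed iterate of $N\mapsto 2^N$. Whenever an elementary function serves as a bound, we take it to be such an iterate. A set is \emph{elementary recursive} if it is decidable in time elementary in the length of the input. Put $\tow(0)=1$ and $\tow(n+1)=2^{\tow(n)}$. Following Schmitz \cite{schmitz}, \Tower{} is the class of sets decidable in time $\tow(f(n))$ for some elementary $f$, and hardness refers to many-one reductions computable in elementary time. By the time hierarchy theorem, a \Tower-hard set is not elementary recursive.

We need the usual construction behind Trakhtenbrot's theorem (cf.\ \cite[Chapter 2]{bgg}).

\begin{lem}\label{trakh}
Let $M$ be a deterministic Turing machine with a single one-way infinite tape, which halts on every input. There are a finite language of binary relation symbols and a polynomial-time map $w\mapsto\psi_w$ from inputs to sentences such that:
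\begin{enumerate}
\item if $M$ accepts $w$ in $t$ steps, then $\psi_w$ has a model with $t+|w|+1$ elements;
\item if $M$ rejects $w$, then $\psi_w$ has no model, finite or infinite.
\end{enumerate}
\end{lem}

\begin{proof}
The sentence says that $<$ is a discrete linear order with endpoints and more than $|w|$ elements. Further relations $C_\gamma(i,j)$ assign to each time $i$ and cell $j$ exactly one label $\gamma$, consisting of a tape letter and possibly the state of the head. The sentence requires that the first row is the initial configuration on $w$, and that consecutive rows obey the local transition rules, with halting configurations repeated. Finally, no rejecting state may occur, and the last row must contain an accepting state.

Part (1) is clear. In any model, the rows with finitely many predecessors follow the computation of $M$. Suppose $M$ rejects at time $t$. If the model has more than $t$ elements then a rejecting state occurs, and otherwise the last row is not accepting. This proves (2).
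\end{proof}

\begin{definition}\label{codes}
A field $K$ \emph{codes large graphs} if there are formulas $\delta_n(u;\overline{c})$ and $\varepsilon_n(u,v;\overline{c},r)$, computable from $n$ in elementary time, with the following property. For every $n$ one can choose parameters $\overline{c}$ in $K$ such that
\begin{enumerate}
\item $\delta_n(u;\overline{c})$ defines a finite set $V$ with at least $\tow(n)$ elements;
\item every binary relation on $V$ is the restriction to $V$ of $\varepsilon_n(u,v;\overline{c},r)$, for some $r$ in $K$.
\end{enumerate}
Here $u,v,r$ may be tuples of a fixed length.
\end{definition}

A finite extension of $K$ of degree $d$ is definable on $K^d$ with parameters. Hence $K$ codes large graphs as soon as one of its finite extensions does. The next result is a quantitative form of the transfer theorem of Ershov used in \cite[\S 2]{tyrrell}; results of this kind are the subject of \cite{ch}.

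\begin{thm}\label{transfer}
A field which codes large graphs is hereditarily \Tower-hard.
\end{thm}

\begin{proof}
Let $K$ be such a field and let $T\subseteq\Th(K)$ be a theory. Take a set in \Tower{}. Its complement is accepted by a machine $M$ as in \emph{Lemma \ref{trakh}}, which halts within $\tow(f(|w|))$ steps for some elementary $f$. Given $w$, put $n=f(|w|)+|w|+1$, so that $\tow(n)\geq\tow(f(|w|))+|w|+1$.

Introduce a variable $r_0$, and a variable $r_R$ for each relation symbol $R$ of $\psi_w$. Let $D(u)$ be the formula $\delta_n(u;\overline{c})\wedge\varepsilon_n(u,u;\overline{c},r_0)$. Obtain $\psi'_w$ from $\psi_w$ by relativising all quantifiers to $D$ and replacing each $R(u,v)$ by $\varepsilon_n(u,v;\overline{c},r_R)$. Let $\psi_w^*$ be the existential closure of $(\exists u\,D(u))\wedge\psi'_w$. This sentence is computable from $w$ in elementary time.

If $M$ rejects $w$, then $\psi_w^*$ has no model, since a model of it would yield a model of $\psi_w$. So $\neg\psi_w^*\in T$. If $M$ accepts $w$, then $\psi_w$ has a model whose domain is a subset of the set $V$ of \emph{Definition \ref{codes}}. Its domain and relations are cut out by suitable $r_0$ and $r_R$, so $K\models\psi_w^*$ and $\neg\psi_w^*\notin T$. Thus $w\mapsto\neg\psi_w^*$ reduces the given set to $T$.
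\end{proof}

\section{Fields of Positive Characteristic}\label{poschar}

Throughout this section $K$ has characteristic $p>0$ and $\wp(y)=y^p-y$. Linear independence and span are taken over $\F_p$.

\subsection{Background}
Recall that $K$ is \emph{PAC} if every geometrically integral variety over $K$ has a $K$-rational point. We first isolate the independence of vertices that the coding requires.

\begin{definition}
An additive subgroup $H\leq K$ is \emph{separating} if, for all $m\geq 0$ and all linearly independent $s_0,\dots,s_m\in K$, there is $x\in K$ with $s_0x\notin H$ and $s_1x,\dots,s_mx\in H$.
\end{definition}

Case (1) below is essentially Duret's argument \cite{duret}, and case (2) is a form of the argument of \cite{ksw}.

\begin{lem}\label{separating}
The subgroup $H$ is separating in each of the following cases:
\begin{enumerate}
\item $K$ is PAC and $H=\wp(K)\neq K$;
\item $K$ is perfect and $H=\wp(K)\neq K$;
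\item $H$ has index $p$ in $K$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $s_0,\dots,s_m$ be linearly independent.

(1) Choose $a\in K\setminus\wp(K)$ and consider the affine curve
\[
\wp(y_0)=s_0x-a,\qquad \wp(y_i)=s_ix\quad(1\leq i\leq m).
\]
Every nontrivial $\F_p$-combination of the right-hand sides has a simple pole at infinity, so it does not lie in $\wp(\overline{K}(x))$. By Artin--Schreier theory, these equations define a field extension of $\overline{K}(x)$ of degree $p^{m+1}$. The coordinate ring of the curve is free over $K[x]$, so the curve is geometrically integral. The $x$-coordinate of any $K$-rational point is as required.

(2) Let $W$ be the span of $s_1,\dots,s_m$. The polynomial $g(T)=\prod_{w\in W}(T-w)$ is additive, say $g(T)=\sum_{j=0}^m g_jT^{p^j}$. Put
\[
f(y)=\sum_{j=0}^m g_j^{1/p^j}\,y^{p^{m-j}}.
\]
Since $z\equiv z^{1/p}$ modulo $\wp(K)$ for every $z\in K$, we have for all $b,y\in K$
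\[
b\,f(y)\equiv\sum_{j=0}^m g_j^{1/p^m}\,b^{p^j/p^m}\,y=g(b)^{1/p^m}\,y \pmod{\wp(K)}.
\]
As $g(s_0)\neq0$, we can choose $y$ with $g(s_0)^{1/p^m}y\notin\wp(K)$. As $g(s_i)=0$ for $i\geq1$, the element $x=f(y)$ is as required.

(3) Let $\ell:K\to\F_p$ be a linear form with kernel $H$. For $s\neq0$ the form $x\mapsto\ell(sx)$ is nonzero, because $K$ is a field. Hence the forms $x\mapsto\ell(s_ix)$ are linearly independent, and they take any prescribed values simultaneously.
\end{proof}

\begin{lem}\label{span}
Let $H\leq K$ be separating and let $S\subseteq K$ be finite.
\begin{enumerate}
\item The span of $S$ is $\{u\in K : \text{for all } x\in K,\ Sx\subseteq H \text{ implies } ux\in H\}$.
\item If $S$ is linearly independent, then every subset of $S$ has the form $\{s\in S: sr\in H\}$ for some $r\in K$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The displayed set is a subgroup containing $S$, so it contains the span. If $u$ is outside the span, apply the definition with $s_0=u$ and with $s_1,\dots,s_m$ a basis of the span.

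(2) For each $s\in S$ choose $x_s$ with $sx_s\notin H$ and $s'x_s\in H$ for all other $s'\in S$. Given $S_0\subseteq S$, take $r=\sum_{s\in S\setminus S_0}x_s$.
\end{proof}

When $H=\wp(K)$, part (1) is a statement of Galois theory. It says that the extension $\wp(y)=ux$ of $K(x)$ lies in the compositum of the extensions $\wp(y)=sx$, $s\in S$, exactly when it splits at every affine rational point at which they all split. To apply it repeatedly, we must turn a span back into an independent set.

\begin{lem}\label{indep}
Let $K$ be infinite and $V\subseteq K$ finite. There is $c\in K\setminus V$ such that the elements $1/(c-v)$, $v\in V$, are linearly independent.
\end{lem}

\begin{proof}
The rational functions $1/(T-v)$ have distinct poles, so their nontrivial $\F_p$-combinations are nonzero. There are finitely many such combinations, each with finitely many zeros. Choose $c$ outside $V$ and outside all of these zeros.
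\end{proof}

\subsection{Results}

\begin{cons}\label{towercons}
Let $\eta(z)$ be a formula, possibly with parameters, defining a separating subgroup $H$ of $K$. Let $\delta_0(u)$ be $u=0$. Given $\delta_n$, with parameter variables $c_0,\dots,c_{n-1}$, let $\delta_{n+1}(u)$ be
\[
\forall x\,\Bigl(\forall v\,\forall s\,\bigl(\delta_n(v)\wedge s(c_n-v)=1\rightarrow\eta(sx)\bigr)\rightarrow\eta(ux)\Bigr),
\]
with bound variables renamed as necessary. The formula $\delta_n$ occurs only once in $\delta_{n+1}$, so $\delta_n$ has length $O(n)$. Let $\varepsilon(u,v;c,d,r)$ be
\[
\exists s\,\bigl(s(c-u-dv)=1\wedge\eta(sr)\bigr).
\]
\end{cons}

\begin{thm}\label{codethm}
An infinite field of characteristic $p$ with a definable separating subgroup codes large graphs.
\end{thm}

\begin{proof}
We choose $c_0,c_1,\dots$ in turn so that each $\delta_n$ defines a finite subgroup $V_n\leq K$. We start with $V_0=\{0\}$. Given $V_n$, choose $c_n$ by applying \emph{Lemma \ref{indep}} to $V_n$. By \emph{Lemma \ref{span} (1)}, $V_{n+1}$ is the span of the independent elements $1/(c_n-v)$, $v\in V_n$. Hence
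\[
|V_{n+1}|=p^{|V_n|},\qquad\text{and so}\qquad |V_n|\geq\tow(n).
\]

Fix $n$ and put $V=V_n$. Choose $d\in K$ which is not a quotient of two elements of $V$. As $V$ is a group, $(u,v)\mapsto u+dv$ is injective on $V^2$. Choose $c$ by applying \emph{Lemma \ref{indep}} to $V+dV$. The elements $1/(c-u-dv)$, indexed by $(u,v)\in V^2$, are then linearly independent. By \emph{Lemma \ref{span} (2)}, every subset of $V^2$ is cut out by $\varepsilon(u,v;c,d,r)$ for some $r\in K$.
\end{proof}

\begin{cor}\label{hardcor}
Let $K$ be an infinite field of characteristic $p$. Then $K$ is hereditarily \Tower-hard in each of the following cases:
\begin{enumerate}
\item $K$ is perfect or PAC, and has a finite separable extension of degree divisible by $p$;
\item $K=\F_q((t))$.
\end{enumerate}
In particular, every pseudofinite field of positive characteristic is hereditarily \Tower-hard.
\end{cor}

\begin{proof}
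By \emph{Theorem \ref{transfer}} it suffices to show that $K$ codes large graphs.

(1) Some finite Galois group over $K$ contains an element of order $p$. Its fixed field $L$ has a cyclic extension of degree $p$, so $\wp(L)\neq L$. Also $L$ is perfect if $K$ is, and PAC if $K$ is \cite[\S 11.2]{fj}. By \emph{Lemma \ref{separating}} and \emph{Theorem \ref{codethm}}, $L$ codes large graphs, and hence so does $K$.

(2) Let $H$ consist of the series whose constant term lies in $\wp(\F_q)$. This subgroup has index $p$. We claim that
\[
H=\wp(K)+tK^p+\dots+t^{p-1}K^p,
\]
so that $H$ is definable. The sum $tK^p+\dots+t^{p-1}K^p$ consists of the series supported on exponents prime to $p$, and the constant term of $\wp(y)$ is $\wp$ of the constant term of $y$. This gives the inclusion $\supseteq$. Conversely, $\wp(K)$ contains $\wp(\F_q)$ and $t\F_q[[t]]$, and every monomial of negative degree is congruent modulo $\wp(K)$ to a monomial of degree prime to $p$. The claim follows, and \emph{Lemma \ref{separating} (3)} and \emph{Theorem \ref{codethm}} apply.

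Finally, a pseudofinite field is infinite and perfect, and has an extension of every degree.
\end{proof}

\begin{remark}
Chatzidakis, van den Dries \& Macintyre \cite{cdmfinite} attach to each formula $\varphi(u;\overline{c})$ a constant $C$ such that every set it defines in $\F_q$ has at most $C$ or at least $q/C$ elements. Take $\eta(z)$ to be $\exists y\,(y^2+y=z)$. The proof of \emph{Theorem \ref{codethm}} shows that $\delta_n$ defines a set of exactly $\tow(n)$ elements in $\F_{2^r}$, for all large $r$. So $C$ is not elementary in the length of $\varphi$.
\end{remark}

\section{Finite Fields}\label{finite}

We now show that a tower of linear height always suffices. The argument is a form of Ax's decomposition--intersection procedure \cite{ax} and of Kiefe's quantifier elimination \cite{kiefe}, arranged so that the bounds are easy to follow.

\subsection{Background}
Let $\Omega$ be an algebraically closed field. The \emph{degree} of a Zariski closed subset of $\Omega^m$ is the sum of the degrees of its irreducible components.

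\begin{fact}[Heintz \cite{heintz}]\label{bezout}
We have $\deg(Y\cap Y')\leq\deg Y\cdot\deg Y'$. The zero set of any family of polynomials of degree at most $d\geq1$ has degree at most $d^m$. A closed set of degree at most $\beta\geq1$ is the zero set of a family of polynomials of degree at most $\beta$.
\end{fact}

\begin{fact}\label{qe}
Fix $j$. A formula of length $N$ with at most $j$ quantifier alternations is equivalent, in all algebraically closed fields simultaneously, to a quantifier-free formula of length elementary in $N$.
\end{fact}

Indeed, it suffices to treat one block of existential quantifiers. After passing to disjunctive normal form and replacing $g\neq0$ by $\exists w\,(wg=1)$, this block asserts that a system of equations is solvable. The effective Nullstellensatz \cite{kollar}, whose degree bound does not depend on the field, turns this into the unsolvability of a linear system of elementary size. That is a condition on minors.

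\begin{fact}\label{lw}
Let $Z\subseteq\A^m$ be a geometrically irreducible variety over $\F_q$ of degree at most $\beta$. If $q>100(m+1)\beta^5$, then $Z(\F_q)\neq\emptyset$.
\end{fact}

This is trivial in dimension $0$. In dimension $e>0$ it follows from the estimate
\[
\bigl|\,|Z(\F_q)|-q^e\,\bigr|\leq\beta^2q^{e-1/2}+5\beta^{13/3}q^{e-1}\qquad\text{for } q>2(e+1)\beta^2,
\]
due to Cafure \& Matera \cite{cm}.

\begin{fact}\label{cheb}
Let $L/\Q$ be a finite Galois extension with discriminant $d_L$, and let $\Delta\geq1$ be an integer. Every conjugacy class of $\Gal(L/\Q)$ is the Frobenius class of an unramified prime $p\nmid\Delta$ which is elementary in $|d_L|+\Delta$.
\end{fact}

Lagarias, Montgomery \& Odlyzko \cite{lmo} give an unramified prime $p\leq 2|d_L|^A$ in each class, with $A$ an absolute constant. To avoid the divisors of $\Delta$, apply their theorem to $L(\mu_{4\Delta})$, in which these primes ramify.

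\begin{definition}
A \emph{twisted formula} $\Theta(\overline{x})$ is a finite disjunction of expressions
\[
\exists\overline{z}\,\bigl(\theta(\overline{x},\overline{z})\wedge\sigma\overline{z}=\tau\overline{z}\bigr),
\]
where $\theta$ is a quantifier-free $\mathcal{L}_r$-formula and $\tau$ is a permutation of the coordinates of $\overline{z}$. To evaluate it at a tuple from $\F_q$, let $\overline{z}$ range over $\Omega=\overline{\F}_q$ and let $\sigma$ be the map $z\mapsto z^q$.
\end{definition}

Quantifier-free formulas are twisted formulas. Twisted formulas are also closed under existential quantification over $\F_q$: add the quantified variable to $\overline{z}$ as a coordinate fixed by $\tau$. The work lies in negation.

\subsection{Results}

\begin{lem}\label{step}
There is an elementary function $E_0$ with the following property. For every twisted formula $\Theta(\overline{x})$ of length at most $N$ there is a quantifier-free formula $\xi(\overline{x},y,y')$ of length at most $E_0(N)$, where $y,y'$ are tuples of equal length, such that:
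\begin{enumerate}
\item for every algebraically closed $\Omega$ and every $\overline{a}$ in $\Omega$, the set $X_{\overline{a}}$ defined by $\xi(\overline{a},y,y')$ has at most $E_0(N)$ elements;
\item if $q>E_0(N)$ and $\overline{a}$ lies in $\F_q$, then $\Theta(\overline{a})$ holds if and only if $\sigma y=y'$ for some $(y,y')\in X_{\overline{a}}$.
\end{enumerate}
\end{lem}

\begin{proof}
For a disjunction we may take the union of the sets $X_{\overline{a}}$, after padding tuples with zeros. So assume that $\Theta$ has one disjunct, and that $\theta$ consists of equations and one inequation $g(\overline{x},\overline{z})\neq0$. Let $e$ be the order of $\tau$. Replace the inequation by the equations $w_j\,g(\overline{x},\tau^j\overline{z})=1$ for $j\in\Z/e\Z$, with new variables subject to $\sigma w_j=w_{j+1}$. This does not change the meaning of $\Theta$. We may thus assume that $\theta(\overline{a},\overline{z})$ defines a closed set $V\subseteq\Omega^m$ by equations of degree at most $d$, where $m$ and $d$ are elementary in $N$.

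Put $V_0=\bigcap_j\tau^jV$, and let $V_{i+1}$ be the set of points lying on two distinct irreducible components of $V_i$. The dimension drops at each step, so $V_{m+1}=\emptyset$. By \emph{Fact \ref{bezout}}, $\deg V_{i+1}\leq(\deg V_i)^2$, so every $V_i$ has degree at most $\beta=d^{m2^m}$. Let $\mathcal{Z}$ be the set of irreducible components of $V_0,\dots,V_m$. It has at most $(m+1)\beta$ members.

Suppose now that $\overline{a}$ lies in $\F_q$, with $q>100(m+1)\beta^5$, and put $\Phi=\tau^{-1}\sigma$. Then $\Theta(\overline{a})$ says that $\Phi$ has a fixed point in $V$. We claim that this happens if and only if $\sigma Z=\tau Z$ for some $Z\in\mathcal{Z}$.

Let $\overline{z}\in V$ be a fixed point. Then $\tau^j\overline{z}=\sigma^j\overline{z}\in V$ for all $j$, so $\overline{z}\in V_0$. Take $i$ maximal with $\overline{z}\in V_i$. Then $\overline{z}$ lies on a unique component $Z$ of $V_i$. Since $\Phi$ permutes the components of $V_i$, we get $\Phi Z=Z$. Conversely, suppose $\Phi Z=Z$. By Lang's theorem there is $h\in\mathrm{GL}_m(\Omega)$ with $\sigma(h)=\tau h$, so that $\Phi h=h\sigma$. Then $h^{-1}Z$ is defined over $\F_q$, and it has a rational point by \emph{Fact \ref{lw}}. The image of this point under $h$ is fixed by $\Phi$. This proves the claim.

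It remains to describe $\mathcal{Z}$ by a formula. Let $Y$ be the zero set of some polynomials of degree at most $\beta$. Its \emph{code} $[Y]$ is the reduced row echelon matrix, padded to a square, of the space of all polynomials of degree at most $\beta$ vanishing on $Y$. The code determines $Y$, and $\sigma[Y]=[\sigma Y]$. Set
\[
X_{\overline{a}}=\{([Z],[\tau Z]):Z\in\mathcal{Z}\}.
\]
Then (1) and (2) hold.

By \emph{Fact \ref{bezout}}, a nonempty coded set $Y$ is irreducible if and only if, whenever the product of two polynomials of degree at most $\beta^m$ vanishes on $Y$, one of them does. The components of $V_i$ are its maximal irreducible coded subsets. So the relation between $[V_i]$ and $[V_{i+1}]$ is expressed by a formula of elementary length with an absolutely bounded number of alternations. Quantifying existentially over $[V_0],\dots,[V_m]$ gives such a formula for $X_{\overline{a}}$. Now apply \emph{Fact \ref{qe}}.
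\end{proof}

\begin{lem}\label{negation}
There is an elementary function $E_1$ such that the negation of a twisted formula of length at most $N$ is equivalent, in all $\F_q$ with $q>E_1(N)$, to a twisted formula of length at most $E_1(N)$.
\end{lem}

\begin{proof}
For $\overline{a}$ in $\F_q$, the map $\sigma$ permutes the finite set $X_{\overline{a}}$ of \emph{Lemma \ref{step}}. Hence, for $q>E_0(N)$, $\Theta(\overline{a})$ fails if and only if there are $k\leq E_0(N)$, a permutation $\rho$ of $\{1,\dots,k\}$, and pairs $(y_1,y_1'),\dots,(y_k,y_k')$ such that
\begin{itemize}
\item the pairs list $X_{\overline{a}}$ without repetition, and $y_{\rho(i)}\neq y'_i$ for all $i$;
\item $\sigma(y_i,y_i')=(y_{\rho(i)},y'_{\rho(i)})$ for all $i$.
\end{itemize}
By \emph{Fact \ref{qe}}, the first condition is equivalent to a quantifier-free formula of elementary length. The disjunction over $k$ and $\rho$ is the required twisted formula.
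\end{proof}

\begin{thm}\label{small}
There are a constant $C$ and an elementary function $E$ such that the following holds for every sentence $\varphi$ of length $n$, with $N=\tow(Cn)$.
\begin{enumerate}
\item For $p^r>N$, the truth of $\varphi$ in $\F_{p^r}$ depends only on $p$ and on $r$ modulo $N!$.
\item For every prime power $q>N$ there is a prime power $q'$, with $N<q'\leq E(N)$, such that $\F_q$ and $\F_{q'}$ agree on $\varphi$.
\end{enumerate}
\end{thm}

\begin{proof}
Write $\varphi$ as a quantifier-free formula preceded by $O(n)$ existential quantifiers and negations. Apply \emph{Lemma \ref{negation}} at each negation, and \emph{Lemma \ref{step}} at the end. Each step costs a fixed number of exponentials. So for suitable $C$ we obtain a quantifier-free formula $\xi(y,y')$ of length at most $N$, without parameters. It defines a set $X(\Omega)$ of at most $N$ points in every algebraically closed field $\Omega$. For $q>N$,
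\[
\F_q\models\varphi\iff\sigma y=y'\text{ for some }(y,y')\in X(\overline{\F}_q).
\]
The right-hand side depends only on how $\sigma$ permutes $X(\overline{\F}_q)$. Since $z\mapsto z^p$ acts on this set with order dividing $N!$, we get (1).

By \emph{Fact \ref{qe}}, the set of all coordinates of points of $X(\Omega)$ is defined by a quantifier-free formula in one variable, of length elementary in $N$. Let $P\in\Z[T]$ be the product of the nonzero polynomials occurring in it, and let $b$ be the leading coefficient of $P$. The formula has constant truth value off the roots of $P$, and it defines a finite set. So all these coordinates are roots of $P$ whenever $b\neq0$ in $\Omega$.

Let $L$ be the splitting field of $P$ over $\Q$. Consider the differences of roots of $P$, and the values of the polynomials in $\xi$ at tuples of roots of $P$. The number, degrees and heights of these algebraic numbers are elementary in $N$, as is $|d_L|$. Hence there is a positive integer $\Delta$, elementary in $N$ and divisible by $b\,d_L\,N!$, such that the nonzero ones among them are units at every prime not dividing $\Delta$.

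For $p\nmid\Delta$, reduction modulo a prime of $L$ above $p$ identifies $X(\overline{\Q})$ with $X(\overline{\F}_p)$, and the Frobenius element with $z\mapsto z^p$. So the truth of $\varphi$ in $\F_{p^r}$ depends only on the conjugacy class of $\Frob_p^r$ in $\Gal(L/\Q)$. In this case take for $q'$ the prime given by \emph{Fact \ref{cheb}} for this class; it exceeds $N$ because $N!$ divides $\Delta$. If instead $p\mid\Delta$, use (1) to replace $r$ by an exponent in $[N,N+N!)$. This proves (2).
\end{proof}

\begin{cor}\label{complete}
The theory of finite fields and the theory of pseudofinite fields are \Tower-complete. For each prime $p$, so are the theories of finite fields and of pseudofinite fields of characteristic $p$. None of these theories is elementary recursive.
\end{cor}

\begin{proof}
Each of them is a subtheory of the theory of a nonprincipal ultraproduct of fields $\F_{p^r}$, for a fixed $p$. So each is \Tower-hard by \emph{Corollary \ref{hardcor}}.

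For the upper bounds, recall from \cite{ax} that a sentence holds in all pseudofinite fields if and only if it holds in all but finitely many finite fields. Let $\varphi$ and $N$ be as in \emph{Theorem \ref{small}}. Then $\varphi$ holds in all finite fields if and only if it holds in $\F_q$ for all $q\leq E(N)$. It holds in all pseudofinite fields if and only if it holds in $\F_q$ for all $N<q\leq E(N)$, since by (1) a single failure above $N$ gives infinitely many. In characteristic $p$ one tests $\F_{p^r}$ for $r<N+N!$, respectively for $N\leq r<N+N!$. Exhaustive search performs each test in time $\tow(O(n))$.
\end{proof}

\section{Characteristic Zero}\label{zero}

We finish by showing that no tower arises when the characteristic is large compared with the sentence. We combine Galois stratification \cite{fs} with Collins' projection operator \cite{collins}. Galois closures are used in the proof, but the covers handed from one quantifier to the next are never replaced by their Galois closures. This keeps their degrees doubly exponential.

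\subsection{Background}
Fix a sentence of length $n$, in prenex form
\[
\varphi=\mathsf{Q}_1x_1\cdots\mathsf{Q}_mx_m\,\varphi_m(x_1,\dots,x_m),\qquad 1\leq m\leq n,
\]
and put $\varphi_{k-1}=\mathsf{Q}_kx_k\,\varphi_k$. The quantifier-free formula $\varphi_m$ is a Boolean combination of equations $f=0$, with $f$ in a finite set $\cP_m\subseteq\Z[x_1,\dots,x_m]$.

\begin{cons}\label{proj}
Given $\cP_k\subseteq\Z[x_1,\dots,x_k]$, put
\[
b_k=1+\sum_{0\neq f\in\cP_k}\deg_{x_k}f,\qquad \cP_k^+=\cP_k\cup\{1\}\cup\{x_k-j:0\leq j<b_k\}.
\]
Regard each product $h=fg$, with $f,g\in\cP_k^+$, as a polynomial in $x_k$. Let $\cP_{k-1}$ consist of the coefficients of all such $h$, together with the principal subresultant coefficients of $h^*$ and $\partial h^*/\partial x_k$ for every truncation $h^*$ of $h$. We recall that, over a field, the degree of the greatest common divisor of two polynomials is the index of their first nonzero principal subresultant coefficient.

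Let $N_k\geq2$ be the least integer bounding the cardinality of $\cP_k$, the degrees of its members, and the binary logarithms of the sums of the absolute values of their coefficients. Subresultant coefficients are determinants of order at most $4N_k$ in the coefficients of $h^*$ and its derivative. Hence $N_{k-1}\leq N_k^c$ for an absolute constant $c$. As $N_m=O(n)$, all the $N_k$ are bounded by a doubly exponential function $N_*$ of $n$. Put
\[
D=(N_*^2+1)^n,\qquad E_2(n)=(3D\cdot D!)^2.
\]
Let $\Delta$ be the product of the primes up to $E_2(n)$, and let $B=\operatorname{Spec}\Z[1/\Delta]$. Then $b_1\cdots b_m\leq D$, and both $D!$ and the nonzero integers in $\cP_0$ are units on $B$.
\end{cons}

We partition each $\A^k_B$ into \emph{$k$-cells}. Every $k$-cell will be an integral scheme, smooth over $B$, on which each member of $\cP_k$ is either zero or a unit. The only $0$-cell is $B$. Given a $(k-1)$-cell $X$, let $Z_X\subseteq\A^1_X$ be the union, with its reduced structure, of the zero loci of those members of $\cP_k$ that do not vanish identically on $\A^1_X$. The $k$-cells above $X$ are the connected components of $Z_X$ and the complement $U_X=\A^1_X\setminus Z_X$. The next lemma shows that the induction continues.

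\begin{lem}\label{cells}
The scheme $Z_X$ is finite \'etale over $X$, of degree less than $b_k$. Each member of $\cP_k$ is zero or a unit on each $k$-cell above $X$. Moreover $U_X\to X$ has a section $s_X$.
\end{lem}

\begin{proof}
Let $f,g\in\cP_k^+$ be nonzero on $\A^1_X$, and put $h=fg$. Every coefficient of $f$, $g$ and $h$ is zero or a unit on $X$, so each of them is a unit multiple of a monic polynomial over $X$. By the choice of $\cP_{k-1}$, the degree of $\gcd(h,h')$ is the same in all fibres. All residue characteristics are $0$ or exceed $\deg h$, so the number of distinct roots of $h$ is also the same in all geometric fibres.

Since $X$ is normal, the monic irreducible factors of $h$ over the function field of $X$ have regular coefficients. Let $h_0$ be the product of the distinct ones. In each geometric fibre $h_0$ has the same roots as $h$, and their number is $\deg h_0$, as one sees in the generic fibre. Thus $h_0$ is separable in every fibre.

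It follows that the distinct monic irreducible factors of members of $\cP_k^+$ define pairwise disjoint, connected, finite \'etale covers of $X$. The components of $Z_X$ are the covers given by the factors of members of $\cP_k$. This proves the first two assertions. There are fewer than $b_k$ such factors, so some $x_k-j$ with $0\leq j<b_k$ is not among them. Its zero locus is the section $s_X$.
\end{proof}

\begin{cons}\label{covers}
We attach a nonempty finite \'etale cover $Y_X\to X$ to every cell, by downward induction. For an $m$-cell put $Y_X=X$. For a $(k-1)$-cell put
\[
Y_X=s_X^*\,Y_{U_X}\ \sqcup\ \coprod_W Y_W,
\]
where $W$ runs over the components of $Z_X$, and $Y_W$ maps to $X$ through $W$. The degree is multiplied by at most $b_k$ at this step, so $\deg Y_X\leq D$. Let $G_X$ be the image of $\pi_1(X)$ in the permutation group of a geometric fibre of $Y_X$. Its order divides $D!$. Each point $a\in X(\F_q)$ determines a Frobenius conjugacy class in $G_X$.
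\end{cons}

\subsection{Results}

\begin{lem}\label{fibre}
Let $X$ be a $(k-1)$-cell, let $X_1$ be a $k$-cell above it, and let $a\in X(\F_q)$. The set of Frobenius classes in $G_{X_1}$ of the points of $X_1(\F_q)$ above $a$ depends only on the Frobenius class of $a$ in $G_X$, and not otherwise on $a$ or $q$.
\end{lem}

\begin{proof}
Let $\Pi=\pi_1(X)$, and let $\Pi_0$ be the kernel of $\Pi\to G_X$.

Suppose first that $X_1=W$ is a component of $Z_X$. Then $\pi_1(W)$ is an open subgroup of $\Pi$. Since $Y_W$ is part of $Y_X$, the group $\Pi_0$ lies in the kernel of $\pi_1(W)\to G_W$. The Frobenius elements of the rational points of $W$ above $a$ are exactly those $\Pi$-conjugates of $\Frob_a$ that lie in $\pi_1(W)$. Their images in $G_W$ depend only on the class of $\Frob_a$ in $\Pi/\Pi_0$.

Now let $X_1=U=U_X$, put $G=G_U$, and let $\widetilde{Y}\to U$ be the connected Galois cover with group $G$. The complement of $U$ in $\mathbb{P}^1_X$ is a divisor which is \'etale over the regular scheme $X$, and $|G|$ is a unit on $X$. By Abhyankar's lemma \cite[XIII, \S 5]{sga1}, the normalisation of $\mathbb{P}^1_X$ in $\widetilde{Y}$ is obtained near this divisor, \'etale locally, by extracting a root of a local equation. It is therefore smooth and proper over $X$. Its Stein factorisation gives a connected finite \'etale cover $X'\to X$ such that all geometric fibres of $\widetilde{Y}\to X'$ are irreducible.

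The group $G$ acts transitively on the geometric fibres of $X'\to X$. So this cover is Galois with group $G/M$, for some $M\trianglelefteq G$, and $\widetilde{Y}/M=X'\times_XU$. Pulling back along $s_X$ shows that the corresponding map $\Pi\to G/M$ is the composite
\[
\Pi\xrightarrow{\ s_X\ }\pi_1(U)\longrightarrow G\longrightarrow G/M.
\]
It kills $\Pi_0$, because $s_X^*Y_U$ is part of $Y_X$. Thus the class of $\Frob_a$ in $G_X$ determines its class $\kappa$ in $G/M$.

Every rational point of $U$ above $a$ has a Frobenius class lying over $\kappa$. Conversely, let $g\in G$ map into $\kappa$. Then some geometric component $\Gamma$ of the fibre $\widetilde{Y}_a$ is preserved by $g^{-1}\sigma$. Twisting by $g$ makes $\Gamma$ a smooth, geometrically irreducible curve over $\F_q$, whose rational points are the $y\in\Gamma$ with $\sigma y=gy$. Its completion is a tame cover of $\mathbb{P}^1$ of degree at most $D!$, and we have removed the fibres over at most $D$ points, outside of which it is unramified. So the genus, by Riemann--Hurwitz, and the number of removed points are both at most $D\cdot D!$. As $q>(3D\cdot D!)^2$, Weil's bound gives a rational point on the twist of $\Gamma$. Its image in $U(\F_q)$ has Frobenius class that of $g$. Hence the classes that occur are precisely those lying over $\kappa$.
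\end{proof}

\begin{thm}\label{tame}
There is an elementary function $E_3$ such that every sentence $\varphi$ of length $n$ has the following property. For each finite field $F$ of characteristic greater than $E_2(n)$, there are infinitely many primes $p$ such that $F$ and $\F_p$ agree on $\varphi$, and one of them satisfies $E_2(n)<p\leq E_3(n)$.
\end{thm}

\begin{proof}
We show by downward induction on $k$ that, for each $k$-cell $X$, the truth of $\varphi_k$ at $a\in X(\F_q)$ depends only on the Frobenius class of $a$ in $G_X$. For $k=m$ the truth value is constant on $X$, by \emph{Lemma \ref{cells}}. The inductive step is \emph{Lemma \ref{fibre}}, since the $k$-cells above a $(k-1)$-cell $X$ partition $\A^1_X$.

For $k=0$ we have $G_B=\Gal(L/\Q)$, where $L$ is unramified outside $\Delta$ and $[L:\Q]\leq D!$. The discriminant of such a field is elementary in $\Delta+D!$ \cite[\S 1]{serre}, and hence in $n$. The truth of $\varphi$ in $F$ depends only on a conjugacy class of $\Gal(L/\Q)$. By Chebotarev's theorem this is the Frobenius class of infinitely many primes $p\nmid\Delta$, and by \emph{Fact \ref{cheb}} one of them is elementary in $n$.
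\end{proof}

\begin{cor}\label{elemcor}
The theory of the class $\{\F_p: p\text{ prime}\}$ and the theory of pseudofinite fields of characteristic zero are elementary recursive.
\end{cor}

\begin{proof}
By \emph{Theorem \ref{tame}}, a sentence of length $n$ holds in all $\F_p$ if and only if it holds for all $p\leq E_3(n)$. By \cite{ax}, it holds in all pseudofinite fields of characteristic zero if and only if it holds in all but finitely many $\F_p$. By \emph{Theorem \ref{tame}} again, this happens if and only if it holds for all $E_2(n)<p\leq E_3(n)$. Exhaustive search tests both conditions in elementary time.
\end{proof}

\begin{remark}
The covers of \S\ref{poschar} show where \emph{Lemma \ref{fibre}} breaks down in small characteristic. The cover $\wp(y_i)=s_ix$, $1\leq i\leq m$, of the $x$-line is \'etale for all values of $s_1,\dots,s_m$. Yet its geometric monodromy group shrinks on each of the $(p^m-1)/(p-1)$ hyperplanes on which the $s_i$ are $\F_p$-dependent. A tame cover cannot behave in this way, and \emph{Construction \ref{towercons}} iterates exactly this effect.
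\end{remark}

\begin{remark}
We have not determined the exact complexity of the two theories in \emph{Corollary \ref{elemcor}}. Nor does \emph{Corollary \ref{hardcor}} settle whether $\F_q((t))$ is decidable; it shows that no decision procedure for this field can run in elementary time.
\end{remark}

\end{document}
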